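# Stable blow-up without symmetry for the harmonic map heat flow in dimensions 3 to 6

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $3\le d\le 6$. We prove that the ground-state shrinker of the harmonic map heat flow $\mathbb R^d\to S^d$ is nonlinearly stable under perturbations with no symmetry. On every closed Riemannian $d$-manifold, the data that develop this singularity form a uniformly open set that meets every homotopy class. We also prove the spectral gap observed numerically by Biernat and Bizoń, for all corotational shrinkers, and deduce that there is exactly one such shrinker for each number of equator crossings. No computer assistance is used.

## 1. Introduction

Throughout, $3\le d\le6$ and $m=d-1$. Let $M$ be $\mathbb R^d$ or a closed connected Riemannian $d$-manifold. The harmonic map heat flow into $S^d\subset\mathbb R^{d+1}$ is
$$u_t=\Delta u+|\nabla u|^2u.\tag{1.1}$$
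By *data* we mean $C^1$ maps $M\to S^d$ with bounded gradient. By standard local theory, such data have a unique solution, smooth for $t>0$, which continues as long as its gradient stays bounded.

Put $\varrho(r)=r^me^{-r^2/4}$. For $\alpha>0$ let $f_\alpha$ be the regular solution of
$$(\varrho f')'=m\varrho\,r^{-2}\sin f\cos f,\qquad f(0)=0,\quad f'(0)=\alpha.\tag{1.2}$$
We call $f=f_\alpha$ a *profile* if it is bounded. A profile defines a corotational shrinker
$$U(y)=(\sin f(r)\,\omega,\ \cos f(r)),\qquad y=r\omega,\quad \omega\in S^m,$$
and $U(x/\sqrt{T-t})$ solves (1.1) on $\mathbb R^d$.

### Previous results

Finite-time blow-up for $d\ge3$ goes back to Coron–Ghidaglia [CG] and Chen–Ding [CD]. Their arguments do not describe the singularity. Fan [F] constructed infinitely many profiles for $3\le d\le6$; see also Gastel [G]. Bizoń and Wasserman [BW] showed that there are none for $d\ge7$.

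Biernat and Bizoń [BB] gave numerical evidence that the monotone profile governs generic corotational blow-up. For the corotational linearizations at Fan's profiles, they "checked numerically (but were unable to prove analytically)" that there are no eigenvalues in $(-1,0]$.

The best stability results known to me are the following. All are restricted to **corotational perturbations on $\mathbb R^d$**.

- For $d=3$, Biernat and Donninger [BD] constructed a spectrally stable monotone profile with computer assistance. Biernat, Donninger and Schörkhuber [BDS] proved its nonlinear stability.
- Angerer, Kistner and Schörkhuber [AKS] extended this to $d=4,5,6$, again with computer assistance. For the other profiles they proved stability up to an undetermined finite codimension.
- Wittenstein [Wi] treated slightly perturbed target spheres.

Without symmetry, there are stability results for explicit self-similar solutions of other equations. These include wave maps [DM], the three-dimensional Keller–Segel system [LZ], and, at the level of modes, the five-dimensional Yang–Mills flow [GW]. I know of no such result for (1.1), whose profiles have no known closed form.

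### New results

Let $\sigma=e^{-|y|^2/4}$, $\Delta_\sigma=\Delta-\frac12y\cdot\nabla$ and $V=|\nabla U|^2$, so that $\Delta_\sigma U+VU=0$. In similarity variables, the linearization of (1.1) at $U$ is $v_\tau=-Jv$. Here $J$ is the self-adjoint operator on $\{v\in L^2_\sigma(\mathbb R^d;\mathbb R^{d+1}):v\cdot U=0\}$ defined by the form
$$Q(v)=\int(|\nabla v|^2-V|v|^2)\,\sigma\,dy,\qquad v\in H^1_\sigma,\quad v\cdot U=0 .$$
It has compact resolvent, because $H^1_\sigma$ embeds compactly in $L^2_\sigma$. Its corotational part is
$$J_0=-\varrho^{-1}\partial_r\varrho\,\partial_r+mr^{-2}\cos 2f .$$

**Theorem A.** For each $n\ge1$ there is exactly one profile $f_n$ that takes the value $\pi/2$ exactly $n$ times, and there are no other profiles. The eigenvalues $\Lambda_1<\Lambda_2<\cdots$ of $J_0$ at $f_n$ satisfy $\Lambda_n=-1$ and $\Lambda_{n+1}>0$.

By Lemma 2.2 below, $f_1$ is the only monotone profile. So it is the profile of [BD] and [AKS]. In the remaining statements, $U$ is the shrinker of $f_1$.

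**Theorem B.** The nonpositive eigenvalues of $J$ are $-1$, $-\frac12$ and $0$. Their eigenspaces are, respectively,
$$\mathbb R\,y\cdot\nabla U,\qquad \{b\cdot\nabla U:b\in\mathbb R^d\},\qquad\{AU:A\in\mathfrak{so}(d+1)\}.$$

The nonlinear result needs some notation. Fix a smooth radial cutoff $0\le\eta\le1$, equal to $1$ on $B_1$ and supported in $B_2$, and put $\eta_L=\eta(\cdot/L)$. Let $p$ be an orthonormal frame at a point $x\in M$, with normal coordinates $\exp_p$, and let $\lambda>0$. We transplant a function $Z$ on $\mathbb R^d$ to $M$ as follows.

- If $M=\mathbb R^d$, we use only the standard frame and identify $p$ with $x$. Set $Z_{p,\lambda}(x+\xi)=Z(\xi/\lambda)$ and $\kappa=0$.
- If $M$ is closed, fix $0<r_M<\operatorname{inj}(M)/4$. Set $Z_{p,\lambda}(\exp_p\xi)=\eta(\xi/r_M)Z(\xi/\lambda)$, extended by zero, and $\kappa=1$. Distances between frames refer to the natural metric on the frame bundle given by the Levi-Civita connection.

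Put
$$\|w\|_{p,\lambda}=|w(x)|+\lambda\|\nabla w\|_{L^\infty(M)}.$$
For $R\in SO(d+1)$, we say that $u_0$ is *$\delta$-close to $(p,\lambda,R)$* if
$$\|u_0-RU_{p,\lambda}\|_{p,\lambda}\le\delta\qquad\text{and}\qquad\kappa\lambda\le\delta^2 .$$

**Theorem C.** There are $\delta_0,\gamma,C>0$, depending only on $M$, with the following property. Let $0<\delta\le\delta_0$, and let the data $u_0$ be $\delta$-close to $(p,\lambda,R)$. Then the solution blows up at a finite time $T$. There are a frame $p_*$ at a point $x_*$ and a rotation $R_*$ such that
$$|T/\lambda^2-1|+\operatorname{dist}(p,p_*)/\lambda+|R_*-R|\le C\delta$$
and
$$\big\|u(t)-R_*U_{p_*,\sqrt{T-t}}\big\|_{p_*,\sqrt{T-t}}\le C\delta\,(1-t/T)^\gamma,\qquad 0\le t<T.\tag{1.3}$$
The solution extends smoothly to $t=T$ on $M\setminus\{x_*\}$.

Let $\mathcal O$ be the set of data for which $T<\infty$ and the left side of (1.3) tends to $0$ as $t\to T$, for some $p_*$ and $R_*$.

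**Corollary D.** The set $\mathcal O$ is open among all data in the topology of uniform convergence. If $M=\mathbb R^d$, it contains $U$, and it contains smooth maps that are constant outside a compact set. If $M$ is closed, it meets every homotopy class of maps $M\to S^d$.

These results do not assert that every generic singularity has this form.

### Method

Our argument resembles the first, and adapts the second, of the two steps that Glogić and Schörkhuber [GS] used for the equivariant Yang–Mills flow.

Their first step is a supersymmetric factorization of the linearized operator through $B_g=g\,\partial_r\,g^{-1}$. There $g$ is the mode generated by time translation, and an integral bound on an explicit potential finishes the argument. We factor through $g=\sin f$ and $g=\cos f$, which come from *rotations of the target*. Each zero of $\cos f$ costs one linear constraint. In return, every remainder has a sign, so no quantitative information on $f$ is needed. Comparing the Jacobi operator with the scalar operator $-\Delta-|\nabla U|^2$ is familiar for harmonic maps into spheres; see [K].

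Their second step, which builds on [BDS], uses the decay of the potential to transfer the Gaussian spectral gap to a norm that controls the nonlinearity. We do this in the Lipschitz norm. We then iterate an improvement of closeness, in the spirit of Allard–Almgren [AA].

## 2. Profiles

The function $f_\alpha/r$ solves a regular radial equation in $\mathbb R^{d+2}$. Hence $f_\alpha$ is smooth, odd in $r$, and smooth in $\alpha$. It is global because the nonlinearity is bounded. Write
$$s=\sin f,\qquad c=\cos f,\qquad h=rf',\qquad\text{so that}\qquad V=(h^2+ms^2)/r^2 .$$
By ODE uniqueness, all crossings of $\pi/2$ are transversal and the zeros of $h$ in $(0,\infty)$ are simple.

Let $H=-\varrho^{-1}\partial_r\varrho\,\partial_r-V$. The components of $\Delta_\sigma U+VU=0$ give
$$Hc=0,\qquad Hs=-mr^{-2}s.\tag{2.1}$$

**Lemma 2.1.** Let $E=h^2-ms^2$. Either $E<0$ on $(0,\infty)$, or $E(r_*)>0$ for some $r_*$. In the first case $0<f<\pi$ on $(0,\infty)$, so $f$ is a profile. In the second case $f$ is strictly monotone and unbounded on $[r_*,\infty)$.

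*Proof.* We have $E(0)=0$ and $rE'=(r^2-2(m-1))h^2$. So $E$ first decreases strictly and then increases strictly. This gives the dichotomy. In the first case $s$ has no positive zero. In the second case $|rf'|\ge E(r_*)^{1/2}$ on $[r_*,\infty)$. ∎

**Lemma 2.2.** Let $f$ be a profile.

1. For $k\ge1$, $f^{(k)}=O(r^{-2-k})$ at infinity. Hence $|\nabla^kU|\le C_k\langle y\rangle^{-k}$, where $\langle y\rangle=(1+|y|^2)^{1/2}$.
2. The function $c$ has finitely many zeros $r_1<\dots<r_n$, with $n\ge1$. The function $h$ has exactly $n-1$ positive zeros, and $|f-\pi/2|$ is increasing on $[r_n,\infty)$.

*Proof.* Since $|h|<\sqrt m$, the function $\varrho f'$ vanishes at $0$ and at $\infty$. Integrating (1.2) from infinity gives
$$f'(r)=-\frac m2\,r^{-m}\int_0^\infty(r^2+z)^{\frac{m-3}2}\,(sc)\big(\sqrt{r^2+z}\big)\,e^{-z/4}\,dz.\tag{2.2}$$
Part 1 follows by differentiation and induction.

Since $V\le 2m/r^2$, the function $r$ satisfies $Hr\ge r/2-3m/r>0$ for $r^2>6m$. By Sturm comparison, $c$ has at most one zero in that region. So $c$ has finitely many zeros.

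By (1.2), $\varrho f'$ is strictly monotone on each nodal interval of $c$. As it vanishes at $0$ and $\infty$, we get $n\ge1$, and $f'\neq0$ on $(0,r_1]\cup[r_n,\infty)$. By Rolle's theorem and monotonicity, $f'$ has exactly one zero in each $(r_j,r_{j+1})$. The last claim follows from (2.2). ∎

## 3. The spectrum

In this section $f$ is any profile, with $n$ crossings. The symmetries of (1.1) give
$$J(y\cdot\nabla U)=-y\cdot\nabla U,\qquad J\partial_iU=-\tfrac12\partial_iU,\qquad J(AU)=0\quad (A\in\mathfrak{so}(d+1)).\tag{3.1}$$

### 3.1 Two factorizations

Let $\mathcal D$ be the space of radial functions in $H^1_\sigma(\mathbb R^d)$. Put
$$q(\phi)=\int_0^\infty(\phi'^2-V\phi^2)\varrho\,dr,\qquad B_g\phi=g\,(\phi/g)'.$$

**Lemma 3.1.** For all $\phi\in\mathcal D$,
$$q(\phi)+m\int r^{-2}\phi^2\varrho=\int(B_s\phi)^2\varrho.\tag{3.2}$$
If moreover $\phi(r_1)=\dots=\phi(r_n)=0$, then
$$q(\phi)=\int(B_c\phi)^2\varrho.\tag{3.3}$$

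*Proof.* For $\phi\in C_c^\infty(\{r>0:g(r)\ne0\})$, integration by parts gives
$$q(\phi)=\int\Big((B_g\phi)^2+\frac{Hg}{g}\phi^2\Big)\varrho.$$
By (2.1), both identities hold for such $\phi$.

Since $d\ge3$, $C_c^\infty(0,\infty)$ is dense in $\mathcal D$. Functions supported away from the $r_j$ are dense in the subspace where $\phi(r_j)=0$ for all $j$.

It remains to see that both sides are continuous in $H^1_\sigma$. For (3.2), use $|s'/s|\le\sqrt m/r$ and Hardy's inequality in $\mathbb R^d$. For (3.3), use the one-dimensional Hardy inequality at each $r_j$; away from these points $c'/c$ is bounded. ∎

### 3.2 Separation of variables

Let $\nu=(c\,\omega,-s)$. A field $v\perp U$ can be written $v=a\nu+(\xi,0)$, where $a$ is scalar and $\xi(r,\cdot)$ is a vector field on $S^m$. Let $D$ denote the covariant derivative on $S^m$. Using $(\omega,0)=c\nu+sU$, we find for $X$ tangent to $S^m$
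$$\partial_rv=a_r\nu+(\xi_r,0)-af'U,$$
$$\partial_Xv=(Xa-c\,\xi\cdot X)\nu+(D_X\xi+acX,0)-s(\xi\cdot X)U.$$
Square these and integrate the term $2ca\operatorname{div}\xi$ by parts on $S^m$. The result is
$$\begin{aligned}Q(v)=\int_0^\infty\!\!\int_{S^m}\Big[&a_r^2+|\xi_r|^2-V(a^2+|\xi|^2)\\&+\frac{|Da|^2+(h^2+mc^2)a^2+|D\xi|^2+|\xi|^2-4c\,\xi\cdot Da}{r^2}\Big]\varrho\,d\omega\,dr.\end{aligned}\tag{3.4}$$
Each term is finite by Hardy's inequality.

Expand $a$ in orthonormal spherical harmonics $Y$, of degree $\ell$ and eigenvalue $\mu=\ell(\ell+m-1)$. Write $\xi$ as a divergence-free field plus a series in the orthonormal fields $DY/\sqrt\mu$, $\ell\ge1$. The form (3.4) splits accordingly. From now on $a,b\in\mathcal D$ denote the coefficients of $Y$ and $DY/\sqrt\mu$.

Bochner's formula gives $\int|D^2Y|^2=\mu(\mu-m+1)$. Also $h^2+mc^2-r^2V=2mc^2-m$. So the summands are
$$Q_0(a)=q(a)+\int\frac{h^2+mc^2}{r^2}\,a^2\varrho\tag{3.5}$$
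and, for $\ell\ge1$,
$$Q_\ell(a,b)=\int a'^2\varrho+q(b)+\int\frac{(\mu-m+2mc^2)a^2-4\sqrt\mu\,c\,ab+(\mu-m+2)b^2}{r^2}\,\varrho,$$
together with the divergence-free part. We treat them in turn.

**(i) Degree $0$.** The functions $h$ and $c$ have no common zero. By (3.3) and (3.5), $Q_0(a)>0$ whenever $a\ne0$ vanishes at $r_1,\dots,r_n$.

**(ii) Degree $1$.** Here $\mu=m$, and the last integrand is a square:
$$Q_1(a,b)=\int a'^2\varrho+q(b)+2\int\frac{(\sqrt m\,ca-b)^2}{r^2}\,\varrho .$$
If $b$ vanishes at $r_1,\dots,r_n$, then $Q_1\ge0$ by (3.3). Equality forces $(a,b)\in\mathbb R\,(1,\sqrt m\,c)$. For $Y$ proportional to $\omega_i$, the corresponding field is a multiple of $(c\,e_i,-s\,\omega_i)$, which has the form $AU$.

**(iii) Degree $\ell\ge2$.** By (3.2), $Q_\ell$ is bounded below by the integral, against $r^{-2}\varrho$, of the quadratic form with matrix
$$\begin{pmatrix}\mu-m+2mc^2&-2\sqrt\mu\,c\\-2\sqrt\mu\,c&\mu-2m+2\end{pmatrix}.$$
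Since $\mu\ge2m+2$, the upper diagonal entry is positive and the lower one is at least $4$. The determinant is therefore at least $4(\mu s^2+2mc^2-m)\ge4m$. So $Q_\ell$ is positive definite.

**(iv) Divergence-free $\xi$.** Apply (3.2) to the coefficients of $\xi$ in an orthonormal basis. The contribution to $Q$ becomes
$$\int_0^\infty\!\!\int_{S^m}\Big[s^2|\partial_r(\xi/s)|^2+\frac{|D\xi|^2-(m-1)|\xi|^2}{r^2}\Big]\varrho .$$
For divergence-free fields, integration by parts on $S^m$ gives
$$\int_{S^m}\big(|D\xi|^2-(m-1)|\xi|^2\big)=\tfrac12\int_{S^m}|D\xi+(D\xi)^T|^2.$$
So the contribution is nonnegative. It vanishes only if $\xi$ is $s$ times a fixed Killing field. Such a field again has the form $AU$.

### 3.3 The eigenvalue statement in Theorem A

The form of $J_0$ is $Q_0$. By (i) it is positive definite on a subspace of codimension $n$. Hence $\Lambda_{n+1}>0$.

Since $y\cdot\nabla U=h\nu$, we have $J_0h=-h$. The restrictions of $h$ to its $n$ nodal intervals span an $n$-dimensional space on which $Q_0(a)=-\int a^2\varrho$. By min–max, $\Lambda_n\le-1$. As $-1$ is an eigenvalue and $\Lambda_{n+1}>0$, we get $\Lambda_n=-1$. ∎

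### 3.4 Proof of Theorem B

Let $n=1$. Define a subspace $\mathcal W$ of the form domain by $d+1$ linear conditions: the degree-$0$ coefficient $a$ and the $d$ degree-$1$ coefficients $b$ vanish at $r_1$. By (i)–(iv), $Q\ge0$ on $\mathcal W$, with equality only for fields $AU$.

Let $\mathcal E$ be the span of the eigenfunctions with nonpositive eigenvalue. Then $Q\le0$ on $\mathcal E$, so $\mathcal E\cap\mathcal W\subset\{AU\}$. Therefore
$$\dim\mathcal E\le d+1+\dim\mathfrak{so}(d+1).$$
The $\partial_iU$ are independent, since they are independent at $0$. The map $A\mapsto AU$ is injective, since the image of $U$ spans $\mathbb R^{d+1}$. So the eigenfunctions (3.1) already span a space of this dimension. ∎

## 4. Classification of profiles

We now finish the proof of Theorem A. Let $N(\alpha)$ be the number of solutions of $f_\alpha=\pi/2$. It is finite by Lemmas 2.1 and 2.2. The shooting setup is Fan's. The new point is Step 2.

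**Step 1. If $f_{\alpha_*}$ is not a profile, then nearby $f_\alpha$ are not profiles and $N$ is constant near $\alpha_*$.**

Choose $r_*$ with $E(r_*)>0$ and $(f(r_*)-\pi/2)f'(r_*)>0$. These conditions are open in $\alpha$. By Lemma 2.1 they exclude crossings in $[r_*,\infty)$. The crossings in $(0,r_*)$ are transversal, so their number is locally constant.

**Step 2. If $f=f_{\alpha_*}$ is a profile with $n$ crossings, then no other nearby $f_\alpha$ is a profile. Moreover $N=n$ just below $\alpha_*$ and $N=n+1$ just above.**

The function $\zeta=\partial_\alpha f_\alpha|_{\alpha_*}$ is the regular solution of $J_0\zeta=0$ with $\zeta'(0)=1$. Conjugation by $r$ turns $J_0$ into the radial part of $-\Delta_\sigma$ on $\mathbb R^{d+2}$ plus a bounded potential. So $J_0$ is limit point at both ends.

By the Sturm oscillation theorem [We, Ch. 14], the number of positive zeros of $\zeta$ equals the number of negative eigenvalues of $J_0$. By §3.3 this number is $n$. Since $0$ is not an eigenvalue, $\zeta\notin L^2(\varrho\,dr)$.

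Put $\epsilon=(-1)^n$. By the above and Lemma 2.2, there is $c_0>0$ such that for all large $r$,
$$\epsilon\zeta>0,\qquad \epsilon(\pi/2-f)\ge c_0,\qquad|h|<c_0,\qquad r^2>4m.\tag{4.1}$$
The function $\epsilon\zeta/r$ is not eventually nonincreasing, because $\zeta\notin L^2(\varrho\,dr)$. So we can fix $r_*$ such that (4.1) holds on $[r_*,\infty)$ and $\epsilon r_*\zeta'(r_*)>\epsilon\zeta(r_*)$.

For $\alpha\ne\alpha_*$ close to $\alpha_*$, put $z=\epsilon(f_\alpha-f)/(\alpha-\alpha_*)$. Then $rz'>z>0$ at $r_*$, and
$$(\varrho z')'=k(r)\,r^{-2}\varrho z\qquad\text{with }|k|\le m.$$
The quotient $\psi=rz'/z$ satisfies
$$r\psi'=-\psi^2+(r^2/2-m+1)\psi+k.\tag{4.2}$$
At $\psi=1$ the right side is at least $r^2/2-2m>0$. Hence $rz'>z>0$ on $[r_*,\infty)$, and $z\to\infty$. So $f_\alpha$ is not a profile.

For $\alpha$ near $\alpha_*$ there are exactly $n$ crossings in $(0,r_*]$. On $[r_*,\infty)$ consider
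$$G=\epsilon(f_\alpha-\pi/2)=(\alpha-\alpha_*)z-\epsilon(\pi/2-f).$$
If $\alpha<\alpha_*$, then $G<0$ throughout. If $\alpha>\alpha_*$, then $G(r_*)<0$ and $G\to\infty$. At any zero of $G$,
$$rG'=(\alpha-\alpha_*)rz'+\epsilon h>c_0-|h|>0 .$$
So $G$ has exactly one zero.

**Step 3. For small $\alpha$, $f_\alpha$ is not a profile and $N(\alpha)=1$.**

As $\alpha\to0$, $f_\alpha/\alpha$ converges in $C^1_{\rm loc}$ to the regular solution $z$ of $(\varrho z')'=mr^{-2}\varrho z$. This solution has $z,z'>0$, and (4.2) holds with $k=m$.

If $\psi\le\sqrt m$ everywhere, then $r\psi'\ge(r^2/2-m+1)\psi$, which makes $\psi$ unbounded. So $\psi(r_*)>\sqrt m$ for some $r_*$. For small $\alpha$ we then have $E(r_*)>0$, $f_\alpha'(r_*)>0$, and $f_\alpha<\pi/2$ on $[0,r_*]$. Lemma 2.1 gives the claim.

**Step 4. $N(\alpha)\to\infty$ as $\alpha\to\infty$.**

The functions $f_\alpha(r/\alpha)$ converge in $C^1_{\rm loc}$ to the regular solution of
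$$\varphi''+\frac mr\varphi'=\frac m{r^2}\sin\varphi\cos\varphi,\qquad \varphi'(0)=1.$$
In the variable $\log r$ this is a damped pendulum. Its energy $(r\varphi')^2-m\sin^2\varphi$ decreases strictly from $0$, so $(\varphi,r\varphi')\to(\pi/2,0)$. This equilibrium is a focus, because $(m-1)^2<4m$ for $2\le m\le5$. Thus $\varphi$ crosses $\pi/2$ transversally infinitely often.

**Conclusion.** By Steps 1–3, the profile parameters form a closed discrete subset of $(0,\infty)$ bounded away from $0$. The function $N$ starts at $1$, increases by exactly one just after each profile parameter, and is otherwise constant. By Step 4 there are infinitely many such parameters $\alpha_1<\alpha_2<\cdots$. Hence $N(\alpha_n)=n$ for all $n$. This proves Theorem A. ∎

## 5. Linear decay in the Lipschitz norm

From now on $f=f_1$. Let $X$ be the space of $w\in C^1(\mathbb R^d;\mathbb R^{d+1})$ with
$$\|w\|_X=|w(0)|+\|\nabla w\|_\infty<\infty .$$
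Then $|w(y)|\le\langle y\rangle\|w\|_X$. So $X$ embeds in $H^1_\sigma$, and multiplication by $\eta_L$ is bounded on $X$, uniformly for $L\ge1$. All the modes (3.1) lie in $X$.

Write $\nabla U\cdot\nabla w=\sum_i\partial_iU\cdot\partial_iw$. If $v\cdot U=0$, then $U\cdot\Delta_\sigma v=-2\nabla U\cdot\nabla v$. Hence
$$-Jv=\Delta_\sigma v+Kv,\qquad Kv=Vv+2(\nabla U\cdot\nabla v)U .$$
By Lemma 2.2,
$$|Kv(y)|\le C\langle y\rangle^{-1}\|v\|_X.\tag{5.1}$$
Fix $\beta\in(0,\frac12)$ smaller than the least positive eigenvalue of $J$.

**Proposition 5.1.** Let $v_0\in C^1_c$ with $v_0\cdot U=0$, and let $v(\tau)=e^{-\tau J}v_0$. For each $\tau_1<\infty$,
$$\|v(\tau)\|_X+\tau^{1/2}\|\nabla^2v(\tau)\|_\infty\le C_{\tau_1}\|v_0\|_X\qquad(0<\tau\le\tau_1).\tag{5.2}$$
Moreover
$$v(\tau)=a\,e^{\tau}y\cdot\nabla U+e^{\tau/2}\,b\cdot\nabla U+AU+v_s(\tau),$$
where $a\in\mathbb R$, $b\in\mathbb R^d$, $A\in\mathfrak{so}(d+1)$ and
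$$|a|+|b|+|A|\le C\|v_0\|_X,\qquad\|v_s(\tau)\|_X\le Ce^{-\beta\tau}\|v_0\|_X\quad(\tau\ge0).$$

*Proof.* The semigroup of $\Delta_\sigma$ is $S(\tau)g(y)=(e^{(1-e^{-\tau})\Delta}g)(e^{-\tau/2}y)$. Thus
$$\|\nabla S(\tau)g\|_\infty\le e^{-\tau/2}\|\nabla g\|_\infty,\qquad\|\nabla S(\tau)g\|_\infty\le C(e^\tau-1)^{-1/2}\|g\|_\infty .\tag{5.3}$$
We also have $\|\nabla^2S(\tau)g\|_\infty\le C\tau^{-1/2}\|\nabla g\|_\infty$ and $\|\nabla Kv\|_\infty\le C(\|v\|_X+\|\nabla^2v\|_\infty)$. Picard iteration therefore solves
$$v(\tau)=S(\tau)v_0+\int_0^\tau S(\tau-\tau')Kv(\tau')\,d\tau'$$
with the bound (5.2). This solution equals $e^{-\tau J}v_0$. Indeed, $K:H^1_\sigma\to L^2_\sigma$ is bounded, so energy solutions of $v_\tau=\Delta_\sigma v+Kv$ are unique.

Theorem B gives the decomposition, the bound on $a,b,A$, and
$$\|v_s(\tau)\|_{L^2_\sigma}\le Ce^{-\beta\tau}\|v_0\|_X.$$
The function $v_s$ solves the same parabolic system as $v$. Use interior estimates for $\tau\ge1$ and (5.2) for $\tau\le1$. For each $L\ge1$ this gives
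$$\|v_s(\tau)\|_{C^1(B_L)}\le C_Le^{-\beta\tau}\|v_0\|_X .\tag{5.4}$$
Using (5.1) outside $B_L$, we obtain
$$\|Kv_s(\tau)\|_\infty\le CL^{-1}\|v_s(\tau)\|_X+C_Le^{-\beta\tau}\|v_0\|_X .$$

Let $F(\tau)=\sup_{\tau'\le\tau}e^{\beta\tau'}\|v_s(\tau')\|_X$, which is finite. Since $\beta<\frac12$, the function $e^{\beta\tau}(e^\tau-1)^{-1/2}$ is integrable on $(0,\infty)$. Estimate $\nabla v_s$ by Duhamel's formula and (5.3), and the value at the origin by (5.4). We get
$$F\le C_L\|v_0\|_X+CL^{-1}F.$$
Taking $L$ large finishes the proof. ∎

## 6. Nonlinear stability

Constants $C$ depend only on $M$. Constants $C_\theta$ may also depend on a parameter $\theta$ chosen below.

### 6.1 Changing the parameters

**Lemma 6.1.** There is $\varepsilon_0>0$ with the following property. Let $\kappa\lambda\le1$, $\lambda'=(1+a)\lambda$ and $R'=Re^A$. Let $p'$ be a frame such that
$$\operatorname{dist}(p,p')/\lambda+|a|+|A|\le\varepsilon\le\varepsilon_0 .$$
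Let $\lambda b$ be the normal coordinates, with respect to $p$, of the base point of $p'$. Put $Z=AU-b\cdot\nabla U-a\,y\cdot\nabla U$. Then
$$\|R'U_{p',\lambda'}-RU_{p,\lambda}-RZ_{p,\lambda}\|_{p,\lambda}\le C(\varepsilon^2+\kappa\lambda),\qquad\|Z_{p,\lambda}\|_{p,\lambda}\le C\varepsilon.$$
The norms $\|\cdot\|_{p,\lambda}$ and $\|\cdot\|_{p',\lambda'}$ agree up to a factor $2$.

*Proof.* The last two claims follow from $|b|\le\varepsilon$ and the definitions. For the first, Lemma 2.2 and Taylor's formula in $(a,b,A)$ give
$$\Big\|e^AU\Big(\frac{\cdot-b}{1+a}\Big)-U-Z\Big\|_X\le C\varepsilon^2.\tag{6.1}$$
This settles the case $M=\mathbb R^d$.

Let $M$ be closed. Outside $B(x,r_M/2)$, each of the three functions has gradient $O(1)$. This contributes $O(\lambda)$ to the norm.

Inside that ball all cutoffs equal $1$. The transition map $\Phi(y)=\lambda^{-1}\exp_{p'}^{-1}\exp_p(\lambda y)$ satisfies $\Phi(b)=0$ and
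$$|D\Phi-I|\le C\operatorname{dist}(p,p')\le C\varepsilon\lambda.$$
So $|\Phi(y)-(y-b)|\le C\varepsilon\lambda|y-b|$. By Lemma 2.2, replacing $y-b$ by $\Phi(y)$ in (6.1) changes the value at $0$ and the gradient by $O(\lambda)$. ∎

### 6.2 Improvement of closeness

**Proposition 6.2.** There are $\theta\in(0,\frac18]$ and $\delta_1>0$ with the following property. Let $\delta\le\delta_1$, and let $u(0)$ be $\delta$-close to $(p,\lambda,R)$. Then $u$ exists on $[0,t_1]$, where $t_1=(1-\theta^2)\lambda^2$, and
$$\|u(t)-RU_{p,\sqrt{\lambda^2-t}}\|_{p,\lambda}\le C_\theta\delta\qquad(0\le t\le t_1).\tag{6.2}$$
Moreover $u(t_1)$ is $\frac\delta2$-close to some $(p',\lambda',R')$ with
$$\operatorname{dist}(p,p')/\lambda+|\lambda'/(\theta\lambda)-1|+|R'-R|\le C_\theta\delta .\tag{6.3}$$

*Proof.* We fix $\theta$ at the end, and always take $\delta$ small in terms of $\theta$. We may assume $R=I$.

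Multiply the metric by $\lambda^{-2}$, call the result $g$, and rescale time accordingly. The time interval becomes $[0,1-\theta^2]$. The norm $\|w\|_{p,\lambda}$ becomes $\|w\|:=|w(x)|+\|\nabla w\|_\infty$.

Since $\kappa\lambda\le\delta^2$, we have $\operatorname{Ric}_g\ge-1$. The standard heat semigroup gradient bounds under a lower Ricci bound [BGL] give, for $0<t\le1$,
$$\|\nabla e^{t\Delta_g}\phi\|_\infty\le C\|\nabla\phi\|_\infty,\qquad \|\nabla e^{t\Delta_g}\phi\|_\infty\le Ct^{-1/2}\|\phi\|_\infty.$$
Laplacian comparison gives $(e^{t\Delta_g}\operatorname{dist}(x,\cdot))(x)\le C$. Hence
$$\|e^{t\Delta_g}\phi\|\le C\|\phi\|,\qquad\|e^{t\Delta_g}\phi\|\le Ct^{-1/2}\|\phi\|_\infty.\tag{6.4}$$

Let $y$ be the normal coordinates of $g$ given by $p$. If $M$ is closed, we use them for $|y|\le2r_M/\lambda$. In these coordinates,
$$|g^{ij}-\delta^{ij}|\le C\kappa\lambda^2|y|^2,\qquad|(\Delta_g-\Delta)\phi|\le C\kappa\lambda^2\big(|y|^2|\partial^2\phi|+|y||\partial\phi|\big).\tag{6.5}$$

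**Step 1: a rough bound.** Let $\bar U(t)$ be $U(y/\sqrt{1-t})$, multiplied by $\eta(\lambda y/r_M)$ if $M$ is closed. By Lemma 2.2 and (6.5), $\bar U$ solves (1.1) up to an error bounded by $C_\theta\kappa\lambda^2\le C_\theta\delta^4$. In the region where the cutoff varies, this holds because each term of the equation is separately $O(\lambda^2)$. Also $|\nabla\bar U|\le C_\theta/(1+\operatorname{dist}(x,\cdot))$.

The difference $w=u-\bar U$ satisfies
$$(\partial_t-\Delta_g)w=K_tw+\mathcal N,\qquad K_tw=|\nabla\bar U|^2w+2(\nabla\bar U\cdot\nabla w)\bar U .$$
Here $\mathcal N$ is $2(\nabla\bar U\cdot\nabla w)w+|\nabla w|^2u$ plus the error just described. Since $|u|=1$ and $|w|\le(1+\operatorname{dist}(x,\cdot))\|w\|$,
$$|K_tw|\le\frac{C_\theta\|w\|}{1+\operatorname{dist}(x,\cdot)},\qquad\|\mathcal N\|_\infty\le C_\theta(\|w\|^2+\delta^4).\tag{6.6}$$
By (6.4),
$$\|w(t)\|\le C\delta+C_\theta\int_0^t(t-t')^{-1/2}\big(\|w(t')\|+\|w(t')\|^2+\delta^4\big)\,dt'.$$
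The singular Gronwall inequality and a continuity argument give $\|w(t)\|\le C_\theta\delta$. So the solution exists on the whole interval, and (6.2) holds.

**Step 2: the inner region.** Put $L=\delta^{-1/2}$. On $B_{4L}$ the cutoff in $\bar U$ equals $1$, and $\kappa\lambda^2|y|^2\le16\delta^3$. Define a field on $\mathbb R^d$, orthogonal to $U$, by
$$v_0=\eta_{2L}\big(w(0)-(w(0)\cdot U)U\big).$$
Then $\|v_0\|_X\le C\delta$. On $B_{4L}$, the identity $|U+w(0)|=1$ gives $w(0)\cdot U=-\frac12|w(0)|^2$. Therefore
$$\|\eta_L(w(0)-v_0)\|\le C\delta^2L=C\delta^{3/2}.$$

Let $v(\tau)=e^{-\tau J}v_0$, and let $\bar v(y,t)$ be $v(\tau)$ evaluated at $y/\sqrt{1-t}$, with $\tau=-\log(1-t)$. Then $\bar v$ solves the Euclidean version of $(\partial_t-\Delta_g-K_t)\bar v=0$. By (5.2),
$$\|\bar v(t)\|_X+t^{1/2}\|\partial^2\bar v(t)\|_\infty\le C_\theta\delta.$$

Put $z_{\rm in}=\eta_L(w-\bar v)$. Then $(\partial_t-\Delta_g-K_t)z_{\rm in}$ is a sum of three terms.

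- The term $\eta_L\mathcal N$ is bounded by $C_\theta\delta^2$.
- The metric error on $\bar v$ is bounded by $C_\theta\delta^4t^{-1/2}$, by (6.5).
- The commutator of $\Delta_g+K_t$ with $\eta_L$, applied to $w-\bar v$, is supported in $L\le|y|\le2L$. There $|w-\bar v|\le C_\theta\delta L$, $|\nabla(w-\bar v)|\le C_\theta\delta$ and $|\nabla\bar U|\le C_\theta/L$. So this term is bounded by $C_\theta\delta/L=C_\theta\delta^{3/2}$.

By (6.4), (6.6) and Gronwall's inequality,
$$\|z_{\rm in}(t)\|\le C_\theta\delta^{3/2}.\tag{6.7}$$

**Step 3: the outer region.** Put $z_{\rm out}=(1-\eta_L)w$. It vanishes near $x$, and $\|z_{\rm out}(0)\|\le C\delta$. By (6.6) and the same commutator estimate,
$$|(\partial_t-\Delta_g)z_{\rm out}|\le C_\theta\delta^{3/2}.$$
Hence
$$\|\nabla z_{\rm out}(t)\|_\infty\le C\delta+C_\theta\delta^{3/2}.\tag{6.8}$$
The first constant does not depend on $\theta$.

**Step 4: the new scale.** At time $1-\theta^2$ we have $\tau=\tau_1:=-2\log\theta$. By Proposition 5.1,
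$$w=\eta_LZ(\cdot/\theta)+\eta_L\,v_s(\tau_1)(\cdot/\theta)+z_{\rm in}+z_{\rm out}.$$
After renaming the coefficients, $Z=AU-b\cdot\nabla U-a\,y\cdot\nabla U$ with $|a|+|b|+|A|\le C_\theta\delta$.

We measure the terms in the norm $|w(x)|+\theta\|\nabla w\|_\infty$. In the original metric this is $\|\cdot\|_{p,\theta\lambda}$.

- The second term is at most $C\|v_s(\tau_1)\|_X\le C\theta^{2\beta}\delta$.
- By (6.7) and (6.8), the last two terms together are at most $C\theta\delta+C_\theta\delta^{3/2}$.
- The first term differs from $Z_{p,\theta\lambda}$ only where $|y|\ge L$. Since $|Z|+\langle y\rangle|\nabla Z|\le C_\theta\delta$, the difference has norm at most $C_\theta\delta/L$.

Returning to the original metric, and using $2\beta<1$, we obtain
$$\|u(t_1)-U_{p,\theta\lambda}-Z_{p,\theta\lambda}\|_{p,\theta\lambda}\le C_0\theta^{2\beta}\delta+C_\theta\delta^{3/2},$$
with $C_0$ independent of $\theta$.

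Let $\lambda'=(1+a)\theta\lambda$ and $R'=e^A$. Let $p'$ be the parallel transport of $p$ along the radial geodesic to $\exp_p(\theta\lambda b)$. Then (6.3) holds. Lemma 6.1 at scale $\theta\lambda$ gives
$$\|u(t_1)-R'U_{p',\lambda'}\|_{p',\lambda'}\le2C_0\theta^{2\beta}\delta+C_\theta\delta^{3/2}.$$
Choose $\theta\le\frac18$ with $2C_0\theta^{2\beta}\le\frac14$, and then $\delta_1$ small. The right side is then at most $\delta/2$. Finally, $\kappa\lambda'\le2\theta\kappa\lambda\le(\delta/2)^2$. ∎

### 6.3 Proof of Theorem C

Now $\theta$ is fixed, and we absorb it into the constants. Take $\delta_0\le\delta_1$ small. Iterating Proposition 6.2 gives parameters $(p_k,\lambda_k,R_k)$ and times
$$t_0=0,\qquad t_{k+1}=t_k+(1-\theta^2)\lambda_k^2,$$
such that $u(t_k)$ is $\delta_k$-close to $(p_k,\lambda_k,R_k)$, where $\delta_k=2^{-k}\delta$. We have $\theta/2\le\lambda_{k+1}/\lambda_k\le2\theta$.

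Put $T_k=t_k+\lambda_k^2$. By (6.3),
$$|T_{k+1}-T_k|=|\lambda_{k+1}^2-\theta^2\lambda_k^2|\le C\delta_k\lambda_k^2.$$
So $t_k$ and $T_k$ have a common finite limit $T$. Likewise $p_k\to p_*$ and $R_k\to R_*$. Summing geometric series gives
$$|T-T_k|/\lambda_k^2+\operatorname{dist}(p_k,p_*)/\lambda_k+|R_k-R_*|\le C\delta_k .$$
The case $k=0$ is the bound on the parameters in the theorem.

Let $t\in[t_k,t_{k+1}]$. Then $\sqrt{T_k-t}\in[\theta\lambda_k,\lambda_k]$ and $\sqrt{T-t}=(1+O(\delta_k))\sqrt{T_k-t}$. By (6.2) and Lemma 6.1, the left side of (1.3) is at most $C\delta_k$. Since $1-t/T\ge C^{-1}(\theta/2)^{2k}$, this proves (1.3) with
$$\gamma=\frac{\log2}{2\log(2/\theta)}.$$
In particular $\sqrt{T-t}\,|\nabla u(x_*,t)|\to|\nabla U(0)|>0$. So $T$ is the blow-up time.

It remains to show that $x_*$ is the only singular point. Fix $\varepsilon>0$. On $\{\operatorname{dist}(\cdot,x_*)\ge\varepsilon\}$, (1.3) gives $|\nabla u|^2\le C'(T-t)^{2\gamma-1}$, where $C'$ depends on $\varepsilon$ and $T$. This bound is integrable in time.

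Bochner's formula gives
$$(\partial_t-\Delta)|\nabla u|^2\le C(1+|\nabla u|^2)|\nabla u|^2\le k(t)|\nabla u|^2$$
on this set, for some $k\in L^1(0,T)$. So $e^{-\int_0^tk}|\nabla u|^2$ is a nonnegative subsolution of the heat equation there, and its spatial supremum is integrable in time. The parabolic mean value inequality bounds it on $\{\operatorname{dist}(\cdot,x_*)\ge2\varepsilon\}\times[T/2,T)$. Interior regularity then gives the smooth extension to $t=T$. ∎

## 7. Proof of Corollary D

We need continuous dependence from the uniform norm to $C^1$. This is known (compare [KL]), and we include the short proof.

**Lemma 7.1.** Let $u$ solve (1.1) on $[0,t_0]$ with bounded gradient, where $t_0>0$. Let $\tilde u_0$ be data with $\varepsilon=\|\tilde u_0-u(0)\|_\infty$ sufficiently small. Then the solution $\tilde u$ exists on $[0,t_0]$, and $\|\tilde u(t_0)-u(t_0)\|_{C^1}\le C\varepsilon$. Here the constants may depend on $u$ and $t_0$.

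*Proof.* The difference $z=\tilde u-u$ satisfies
$$|(\partial_t-\Delta)z|\le C(|z|+|\nabla z|)+|\nabla z|^2.$$
As long as $|z|\le\frac12$, this implies $(\partial_t-\Delta)|z|^2\le C|z|^2$. By the maximum principle, $|z|\le C\varepsilon$ on the common interval of existence.

Put $F(t)=\sup_{t'\le t}\sqrt{t'}\,\|\nabla z(t')\|_\infty$. This function is continuous and $F(0+)=0$. For $0<\vartheta\le\frac12$, Duhamel's formula on the intervals $[(1-\vartheta)t',t']$ gives
$$F\le C_\vartheta\,\varepsilon+C\sqrt\vartheta\,(F+F^2).$$
Choose $\vartheta$ small, and then $\varepsilon$ small. By continuity $F\le C\varepsilon$. This also gives existence up to $t_0$. ∎

**Openness.** Let $u_0\in\mathcal O$. For $t_0$ near $T$, the map $u(t_0)$ is $\frac{\delta_0}2$-close to $(p_*,\sqrt{T-t_0},R_*)$. If $\|\tilde u_0-u_0\|_\infty$ is small, Lemma 7.1 shows that $\tilde u(t_0)$ is $\delta_0$-close to the same triple. By Theorem C, $\tilde u_0\in\mathcal O$.

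**Examples on $\mathbb R^d$.** Clearly $U\in\mathcal O$. Let $U^L$ be the corotational map with angle $\eta_Lf_1$. It equals $U$ on $B_L$ and the north pole outside $B_{2L}$, and $\|U^L-U\|_X\le C/L$. So $U^L\in\mathcal O$ for large $L$.

**Examples on closed $M$.** Every homotopy class contains a smooth map $\phi$ equal to the north pole on $B(x,2r_M)$. On that ball, replace $\phi$ by $U^L(\exp_p^{-1}(\cdot)/\lambda)$ with $L=r_M/\lambda$. The resulting map $u_0$ is homotopic to $\phi$, as one sees by scaling the angle to zero.

The difference $u_0-U_{p,\lambda}$ vanishes on $B(x,r_M)$, and its gradient elsewhere is bounded independently of $\lambda$. Hence $\|u_0-U_{p,\lambda}\|_{p,\lambda}=O(\lambda)$. For small $\lambda$, the map $u_0$ is $\delta_0$-close to $(p,\lambda,I)$, and so $u_0\in\mathcal O$. ∎

## References

[AA] W. Allard, F. Almgren, *On the radial behavior of minimal surfaces and the uniqueness of their tangent cones*, Ann. of Math. 113 (1981).

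[AKS] J. Angerer, S. Kistner, B. Schörkhuber, *Existence of a stable shrinker for the corotational harmonic map heat flow in higher space dimensions*, arXiv:2607.27072.

[BB] P. Biernat, P. Bizoń, *Shrinkers, expanders, and the unique continuation beyond generic blowup in the heat flow for harmonic maps between spheres*, Nonlinearity 24 (2011).

[BD] P. Biernat, R. Donninger, *Construction of a spectrally stable self-similar blowup solution to the supercritical corotational harmonic map heat flow*, Nonlinearity 31 (2018).

[BDS] P. Biernat, R. Donninger, B. Schörkhuber, *Stable self-similar blowup in the supercritical heat flow of harmonic maps*, Calc. Var. PDE 56 (2017).

[BGL] D. Bakry, I. Gentil, M. Ledoux, *Analysis and Geometry of Markov Diffusion Operators*, Springer, 2014.

[BW] P. Bizoń, A. Wasserman, *Nonexistence of shrinkers for the harmonic map flow in higher dimensions*, IMRN (2015).

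[CD] Y. Chen, W.-Y. Ding, *Blow-up and global existence for heat flows of harmonic maps*, Invent. Math. 99 (1990).

[CG] J.-M. Coron, J.-M. Ghidaglia, *Explosion en temps fini pour le flot des applications harmoniques*, C. R. Acad. Sci. Paris 308 (1989).

[DM] R. Donninger, F. Moscatelli, *Blowup stability of wave maps without symmetry*, arXiv:2601.19516.

[F] H. Fan, *Existence of the self-similar solutions in the heat flow of harmonic maps*, Sci. China Ser. A 42 (1999).

[G] A. Gastel, *Singularities of first kind in the harmonic map and Yang–Mills heat flows*, Math. Z. 242 (2002).

[GS] I. Glogić, B. Schörkhuber, *Nonlinear stability of homothetically shrinking Yang–Mills solitons in the equivariant case*, arXiv:1910.03306.

[GW] J. Greilhuber, D. Wallauch, *On the mode stability of a self-similar blow-up of Yang–Mills heat flow in five dimensions*, arXiv:2611.28320.

[K] M. Karpukhin, *Index of minimal spheres and isoperimetric eigenvalue inequalities*, Invent. Math. 223 (2021).

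[KL] H. Koch, T. Lamm, *Geometric flows with rough initial data*, Asian J. Math. 16 (2012).

[LZ] Z. Li, T. Zhou, *Nonradial stability of self-similar blowup to Keller–Segel equation in three dimensions*, arXiv:2501.07073.

[We] J. Weidmann, *Spectral Theory of Ordinary Differential Operators*, Lecture Notes in Math. 1258, Springer, 1987.

[Wi] A. Wittenstein, *Stable blowup for the harmonic map heat flow into perturbed spheres*, arXiv:2608.03332.
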